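\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\operatorname{cost}}

\title[Pointwise ergodic theorems near $L^1$]{Sharp pointwise ergodic theorems near $L^1$ along $\lfloor n\log n\rfloor$, $\lfloor n^c\rfloor$ and other Hardy sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
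We prove that the ergodic averages
\[
\frac1N\sum_{n=1}^N f(T^{\lfloor n\log n\rfloor}x)
\]
converge almost everywhere for $f\in L\log\log\log L$, and that in every aperiodic system they diverge for some function in any larger Orlicz class. In particular, the pointwise ergodic theorem along $\lfloor n\log n\rfloor$ is false on $L^1$. More generally, we find the exact integrability condition along $\lfloor a(n)\rfloor$ for every Hardy field function $a$ that grows faster than $x$ and is $O(x^c)$ for some $c<4/3$. We also prove the $L^1$ theorem along $\lfloor n^c\rfloor$ for $1<c<4/3$, and show that the weak type $(1,1)$ constant has exact order $\log\log\frac1{c-1}$ as $c\to1^+$.
\end{abstract}

\maketitle

\section{Introduction}

One definition is needed to state our results.

\begin{definition}
A function $a\colon[1,\infty)\to\R$ is \emph{admissible} if its germ at infinity lies in a Hardy field, $a(x)/x\to\infty$, and $a(x)=O(x^c)$ for some $c<4/3$. For such $a$ put
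\[
\Lambda(t)\coloneqq\frac{a'(t)}{1+ta''(t)},\qquad \Phi_a(t)\coloneqq t\log\log\big(20+\Lambda(t)\big).
\]
The first formula is used for $t\ge t_0$, with $t_0$ large, and $\Lambda(t)\coloneqq\Lambda(t_0)$ for $0\le t<t_0$. A \emph{system} $(X,\mu,T)$ is a standard probability space with an invertible measure-preserving transformation. On a system, and on $\Z$, we set respectively
\[
A_Nf(x)\coloneqq\frac1N\sum_{n=1}^Nf(T^{\lfloor a(n)\rfloor}x),\qquad
\M_af(x)\coloneqq\sup_{N\in\N}\frac1N\sum_{n=1}^N|f(x-\lfloor a(n)\rfloor)|.
\]
\end{definition}

\begin{theorem}\label{thmA}
Let $a$ be admissible.
\begin{enumerate}
\item[(i)] There is a constant $C_a$ such that for all $f\colon\Z\to\mathbb C$ and $\lambda>0$,
\begin{equation}\label{orlicz}
\#\{x\in\Z:\M_af(x)>\lambda\}\le C_a\sum_{x\in\Z}\Phi_a\big(|f(x)|/\lambda\big).
\end{equation}
On every system, $A_Nf$ converges almost everywhere whenever $\int\Phi_a(|f|)\,d\mu<\infty$.
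\item[(ii)] Suppose that $a(x)=x^{1+o(1)}$. Let $\Phi\colon[0,\infty)\to[0,\infty)$ be nondecreasing, with $\Phi(0)=0$ and $\liminf_{t\to\infty}\Phi(t)/\Phi_a(t)=0$. Then on every aperiodic system there is a nonnegative $f\in L^1(\mu)$ such that
\[
\int\Phi(f)\,d\mu<\infty\qquad\text{and}\qquad\limsup_{N\to\infty}A_Nf=\infty\quad\text{almost everywhere}.
\]
\end{enumerate}
\end{theorem}

A sequence is called \emph{$L^1$-good} if the averages along it converge almost everywhere for every integrable function on every system. As we shall see, $\Lambda\to\infty$ when $a(x)=x^{1+o(1)}$, and $\Lambda$ is bounded for all other admissible $a$. Hence \emph{for admissible $a$, the sequence $\lfloor a(n)\rfloor$ is $L^1$-good if and only if $\lim\log a(x)/\log x>1$.} For $a(x)=x\log x$ we have $\Lambda(t)\sim\frac12\log t$, so the exact class is $L\log\log\log L$. For $a(x)=x\log\log x$ it is $L\log\log\log\log L$.

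The theory on $L^p$, $p>1$, goes back to Bourgain \cite{Bo}. Hardy sequences were treated by Boshernitzan, Kolesnik, Quas and Wierdl \cite{BKQW}; see also \cite{OK}. At $p=1$, Rosenblatt and Wierdl \cite{RW} conjectured that no sequence of zero Banach density is good. The squares, higher powers and the primes are indeed bad \cite{BM,La2}, because of their uneven distribution in residue classes. However, Buczolich \cite{Bu} disproved the conjecture. Urban and Zienkiewicz \cite{UZ} then showed that $\lfloor n^c\rfloor$ is $L^1$-good for $1<c<1.001$. Mirek \cite{Mi} reached $1<c<30/29$ and allowed slowly varying factors. LaVictoire \cite{La1} proved that random sequences polynomially denser than the squares are good; see \cite{BCK} for recent work on the random model.

These results on smooth sequences leave out the growth rates $x^{1+o(1)}$. To our knowledge the $L^1$ behaviour of $\lfloor n\log n\rfloor$ has remained open. This sequence is denser than every $\lfloor n^c\rfloor$ with $c>1$ and is equidistributed in residue classes, so one might expect it to be good. Theorem~\ref{thmA} shows that it is bad. The obstruction is geometric: it comes from Kakeya sets.

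Our second theorem concerns pure powers. We write $\M_c$ for $\M_a$ with $a(x)=x^c$.

\begin{theorem}\label{thmB}
The sequence $\lfloor n^c\rfloor$ is $L^1$-good for every $c\in(1,4/3)$. Moreover, for each $c_0\in(1,4/3)$,
\[
\|\M_c\|_{\ell^1(\Z)\to\ell^{1,\infty}(\Z)}\simeq_{c_0}\log\log\Big(20+\frac1{c-1}\Big),\qquad 1<c\le c_0.
\]
\end{theorem}

The largest range we know of in the literature is $1<c<7/6$, due to Krause and Sun \cite{KS}. Our starting point was the paper of Daskalakis and Fragkos \cite{DF}. They prove pointwise convergence along $(n,\lfloor n^c\rfloor)$ for $p>1$ and $1<c<2$, and recall that the $L^1$ theorem along $\lfloor n^c\rfloor$ is known only for $c$ near $1$. They also ask whether their bounds for the associated Carleson operators stay uniform as $c$ approaches an integer. Theorem~\ref{thmB} answers the analogous question for the $L^1$ maximal inequality at $c=1$. The constant is finite at $c=1$ and just above it, yet it is unbounded as $c\to1^+$.

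\subsection{Strategy of the proofs}
Let $K=a'(N)$ and $\Delta=Na''(N)$. For $n\simeq N$ the sequence is locally close to an arithmetic progression with difference $K+O(\Delta)$. Write an integer as $jK+s$ and regard it as the point $(j,s)$ of the plane. Short stretches of the sequence then become line segments, whose slope changes by about $\Delta$ each time $n$ doubles. This picture is faithful while $|s|<K/2$, which leaves room for about $\log\Lambda(N)$ dyadic scales.

For the lower bounds we fit a Perron tree \cite{Pe} into these scales. We use the familiar form of the construction with binary digits and slowly moving focal points, as in \cite{Ke,Bi}, together with an $L^2$ argument in the manner of C\'ordoba \cite{Co}. The focal points are placed so that the overlap in the direction $a'(n)$ is proportional to $n$. This cancels the normalization of the average. As a result, about $\log\log\Lambda(N)$ dyadic blocks of $n$ contribute equally to a single level set.

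For the upper bounds we estimate the autocorrelation of the averaging kernel, following Christ \cite{Ch} and Urban and Zienkiewicz \cite{UZ}. We first replace the kernel by a smooth majorant on $\R$. This removes the floor function and leaves a lattice point problem for a single curve. The autocorrelation turns out to have a singular part spread over about $\log\Lambda$ scales. To handle it we use the scheme of Seeger, Tao and Wright \cite{STW} for singular averages in $\R^d$: an exceptional set at small scales, an $L^2$ estimate at large scales, and an $L^1$ estimate in between. We implement this scheme by a greedy selection based on the sizes of sumsets.

Section~2 contains the correlation estimate and Section~3 the maximal inequality. The Perron tree is built in Section~4. Both theorems are deduced in Section~5.

\subsection{A remark on the range of exponents}
The number $4/3$ is the limit of van der Corput's second derivative estimate in our lattice point problem. The same threshold appears in Deshouillers's work \cite{De} on sums of two terms $\lfloor n^c\rfloor$. We have no reason to think that it is a true threshold, and we do not decide whether $\lfloor n^c\rfloor$ is $L^1$-good for non-integer $c\ge4/3$.

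\subsection{Notation}
We write $U\lesssim V$ if $U\le CV$, and $U\simeq V$ if $U\lesssim V\lesssim U$. In Section~2, from \S2.2 on, and in Section~3, constants depend only on the parameter $\eps$ introduced below. In Section~4 they are absolute. We put $e(t)=e^{2\pi it}$, $\hat\psi(\xi)=\int\psi(y)e(-\xi y)\,dy$ and $\tilde\psi(y)=\psi(-y)$. Lebesgue measure is denoted by $|\cdot|$. Throughout,
\[
\Delta(t)\coloneqq ta''(t),\qquad\theta(t)\coloneqq\frac{\Delta(t)}{a'(t)},\qquad\text{so that}\qquad\frac1{\Lambda}=\frac1{a'}+\theta\quad\text{for large }t.
\]

\section{Regular Functions and Correlation Estimates}

\subsection{Regular functions}
To obtain constants that are uniform in $c$, we work under explicit hypotheses.

\begin{definition}
Let $0<\eps<1/20$. A function $a\in C^3([x_0,\infty))$ is \emph{$(\eps,x_0)$-regular} if for all $t\ge x_0$,
\begin{equation}\label{reg}
2\le a'(t)\le t^{1/3-\eps},\qquad t^{-1/8}\le\theta(t)\le\tfrac13,\qquad|t\Delta'(t)|\le\tfrac25\Delta(t).
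\end{equation}
For such a function $\Lambda(t)$ means $a'(t)/(1+\Delta(t))$ for all $t\ge x_0$.
\end{definition}

\begin{lemma}\label{hardy}
Let $a$ be admissible and $c=\lim\log a(x)/\log x$. Then $a$ is $(\eps,x_0)$-regular for some $\eps$ and $x_0$, and
\begin{equation}\label{slow}
\Lambda(y)\le4\Lambda(x)\qquad\text{for large $x$ and }x\le y\le x^2.
\end{equation}
If $c>1$, then $\Lambda\to1/(c-1)$. If $c=1$, then $\Lambda$ eventually increases to infinity, and for large $x$,
\begin{equation}\label{cone}
\Lambda(x)\lesssim_a\log x,\qquad\Delta(x)\ge(\log x)^{-2},\qquad|x\Delta'(x)|\lesssim_a\Delta(x)/\Lambda(x).
\end{equation}
\end{lemma}

\begin{proof}
We use the following standard facts about Hardy fields \cite{Ro}. The field may be enlarged to contain $\R$, $x$ and $\log x$. Its elements are eventually monotone, and any two are eventually comparable. By l'H\^opital's rule, $\lim xb'/b=\lim\log b/\log x$ for every positive element $b$.

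Taking $b=a$ and then $b=a'$ gives $a'=x^{c-1+o(1)}$ and $\theta\to c-1$. Also $a'\to\infty$, because $a(x)/x\to\infty$. If $c>1$, taking $b=\Delta$ gives $x\Delta'/\Delta\to c-1$. All the assertions follow, since $c-1<1/3$.

Let $c=1$. Then $1/\Lambda=1/a'+\theta\to0$. The integral $\int^\infty\Delta(t)\,dt/t$ diverges, so $\Delta\ge(\log x)^{-2}$ eventually. Next, either $\theta\ge1/\log x$ eventually, or $\theta<1/\log x$ eventually. In the first case $\Lambda\le1/\theta\le\log x$. In the second case integration gives $\Lambda\le a'\lesssim_a\log x$, and hence $\theta\gtrsim_a(\log x)^{-3}$.

In both cases $\theta\log^4x$ eventually increases, while $\theta$ eventually decreases. Thus $-4/\log x\le x\theta'/\theta\le0$, and
\[
x\Delta'/\Delta=\theta+x\theta'/\theta=O_a(1/\Lambda).
\]
This proves \eqref{cone} and \eqref{reg}. Finally, $\Lambda/\log^2x$ tends to zero, so it eventually decreases. This gives \eqref{slow}.
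\end{proof}

\subsection{The correlation estimate}
Until the end of Section~3, $a$ is $(\eps,x_0)$-regular. Let $\D$ be the set of powers of two that are at least $4x_0$. For $N\in\D$ we abbreviate
\[
K=a'(N),\qquad\Delta=\Delta(N),\qquad L=NK.
\]
By \eqref{reg}, $a'(t)\simeq K$ and $a''(t)\simeq\Delta/N$ whenever $t\ge x_0$ and $t\simeq N$.

Fix smooth functions $0\le\varphi,\psi\le1$ as follows. The function $\varphi$ is supported in $(1/2,4)$ and equals $1$ on $[1,2]$. The function $\psi$ is even, is supported in $(-3,3)$, and equals $1$ on $[-2,2]$. Let $b$ be the inverse function of $a$. Define functions on $\R$ by
\[
\sigma_N(y)\coloneqq\frac1N\sum_{n}\varphi\Big(\frac nN\Big)\psi(y-a(n)),\qquad
\beta_N(y)\coloneqq\frac{\hat\psi(0)}N\varphi\Big(\frac{b(y)}N\Big)b'(y),
\]
where $\beta_N(y)=0$ for $y<a(x_0)$. Both are supported in a common interval of length $O(L)$, and
\begin{equation}\label{basic}
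\|\sigma_N\|_1\lesssim1,\qquad\|\beta_N\|_\infty\lesssim L^{-1},\qquad\|\beta_N'\|_\infty\lesssim L^{-2}.
\end{equation}
Put $\nu_N\coloneqq\sigma_N-\beta_N$ and $\rho_N\coloneqq\nu_N*\tilde\nu_N$.

The singular part of $\rho_N$ is described by the following objects. Let $\mathcal R_N$ consist of $0$ and of those $R\in\{1,2,4,\dots\}$ with $1/\Delta\le R\le2K/\Delta$. For $R\in\mathcal R_N$ and a large constant $C_0$, set
\[
w_R\coloneqq1+R\Delta,\qquad B_{N,R}\coloneqq\bigcup_{|j|\le R}[jK-C_0w_R,\,jK+C_0w_R],\qquad
\kappa_N\coloneqq\frac1N\sum_{R\in\mathcal R_N}\frac{\one_{B_{N,R}}}{w_R}.
\]
Since $K/\Delta\le N^{1/8}$, we have
\begin{equation}\label{kappa}
2\le\ell_N\coloneqq\#\mathcal R_N\lesssim\log(2+\Lambda(N)),\qquad\max\mathcal R_N\le2N^{1/8},\qquad\|\kappa_N\|_1\lesssim N^{-7/8}.
\end{equation}

\begin{proposition}\label{corr}
If $C_0$ is large enough, then for all $N\in\D$ and $x\in\R$,
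\[
|\rho_N(x)|\lesssim\kappa_N(x)+\frac1L\one_{|x|\le LN^{-1/3}}+\frac{N^{-\eps}}L\one_{|x|\le C_0L}.
\]
\end{proposition}

\begin{proof}
The function $\rho_N$ is even and is supported in $|x|\lesssim L$, so we may assume $0\le x\lesssim L$. Using \eqref{basic}, replacing a sum by an integral, and substituting $y=a(t)$, we get for every real $z$
\[
\int\sigma_N(y)\beta_N(y+z)\,dy=\frac{\hat\psi(0)}N\int\varphi\Big(\frac tN\Big)\beta_N(a(t)+z)\,dt+O\Big(\frac1{NL}\Big)=\beta_N*\tilde\beta_N(z)+O\Big(\frac1{NL}\Big).
\]
Put $\Psi=\psi*\psi$, which is supported in $[-6,6]$. Then
\begin{equation}\label{expand}
\begin{gathered}
\rho_N(x)=N^{-2}r(x)-\beta_N*\tilde\beta_N(x)+O\big((NL)^{-1}\big),\\
r(x)\coloneqq\sum_{m,n}\varphi\Big(\frac mN\Big)\varphi\Big(\frac nN\Big)\Psi\big(a(n)-a(m)-x\big).
\end{gathered}
\end{equation}

\medskip\noindent\textbf{The case $x\le LN^{-1/3}$.}
As $\beta_N*\tilde\beta_N\lesssim1/L$, we only need an upper bound for $r(x)$. Write $n=m+j$ and $g_j(t)=a(t+j)-a(t)$. For $j\ne0$ and $t,t+j\in[N/2,4N]$,
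\[
|g_j(t)|\simeq|j|K,\qquad|g_j(t)-jK|\lesssim|j|\Delta,\qquad|g_j'(t)|\simeq|j|\Delta/N.
\]
Say that $j$ \emph{contributes} if $|g_j(m)-x|\le6$ for some $m$ with $m,m+j\in[N/2,4N]$. A contributing $j$ satisfies $|x-jK|\lesssim1+|j|\Delta$. It also satisfies $|j|\lesssim N^{2/3}$, and so $|j|\Delta\lesssim N$. For $j\neq0$ the number of corresponding $m$ is therefore
\[
\lesssim\min\Big\{N,\,1+\frac N{|j|\Delta}\Big\}\lesssim\frac N{1+|j|\Delta}.
\]
The last bound also holds for $j=0$.

If $|j|\le K/\Delta$, let $R$ be the least element of $\mathcal R_N$ with $R\ge|j|$. Then $w_R\simeq1+|j|\Delta$. The intervals making up $B_{N,R}$ have bounded overlap, because $w_R\lesssim K$. Hence these $j$ contribute $O(\kappa_N(x))$ to $N^{-2}r(x)$.

All contributing $j$ with $|j|>K/\Delta$ have size comparable to one number $J$, by the first estimate on $g_j$. They lie within $O(J\Delta/K)$ of $x/K$, and $J\Delta/K\gtrsim1$, so there are $O(J\Delta/K)$ of them. Their total contribution to $N^{-2}r(x)$ is
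\[
\lesssim\frac1{N^2}\cdot\frac{J\Delta}K\cdot\frac N{J\Delta}=\frac1L.
\]

\medskip\noindent\textbf{The case $LN^{-1/3}<x\lesssim L$.}
For $t\in[N/2,4N]$ put $G(t)=b(a(t)+x)$. Then
\[
G(t)\simeq N,\qquad G(t)-t\simeq x/K,\qquad G'(t)=\frac{a'(t)}{a'(G(t))}\simeq1.
\]
Fix $m$ and write $G=G(m)$. Only integers $n$ with $|n-G|\lesssim1/K$ occur in $r(x)$, and there are $O(1)$ of them. We replace $\varphi(n/N)$ by $\varphi(G/N)$, and $a(n)-a(G)$ by $a'(G)(n-G)$. This causes an error $O(1/(NK))$ for each $m$. Poisson summation in $n$ then gives
\begin{equation}\label{poisson}
r(x)=\sum_{k\in\Z}\sum_mv_k(m)e(-kG(m))+O(1/K),
\end{equation}
where
\[
v_k(t)\coloneqq\varphi\Big(\frac tN\Big)\varphi\Big(\frac{G(t)}N\Big)\frac1{a'(G(t))}\hat\Psi\Big(\frac k{a'(G(t))}\Big),\qquad|v_k|+N|v_k'|\lesssim\frac1K\Big(1+\frac{|k|}K\Big)^{-10}.
\]
The term $k=0$ equals $\int v_0+O(1/K)$. The substitution $y=a(t)$ shows that $\int v_0=N^2\beta_N*\tilde\beta_N(x)$.

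To treat $k\ne0$, let $h=a''/(a')^2$. By \eqref{reg},
\[
-\frac{th'(t)}{h(t)}=1+2\theta(t)-\frac{t\Delta'(t)}{\Delta(t)}\simeq1.
\]
Consequently
\[
G''(t)=\frac{a'(t)^2}{a'(G(t))}\big(h(t)-h(G(t))\big)\simeq\frac Y{N^2},\qquad\text{where }Y\coloneqq\frac{\Delta x}{K^2}.
\]
Here $N^{2/3-1/8}\le Y\lesssim N$.

Van der Corput's estimate \cite[Corollary~8.13]{IK} says that a sum $\sum e(\phi(m))$ over an interval of length $O(N)$, on which $|\phi''|\simeq\lambda$, is $O(N\lambda^{1/2}+\lambda^{-1/2})$. With summation by parts, it bounds the terms $k\ne0$ in \eqref{poisson} by
\[
\sum_{k\ne0}\frac1K\Big(1+\frac{|k|}K\Big)^{-10}\Big((|k|Y)^{1/2}+\frac N{(|k|Y)^{1/2}}\Big)
\lesssim\frac NK\bigg(\Big(\frac{K^3}N\Big)^{1/2}+\Big(\frac KY\Big)^{1/2}\bigg).
\]
Now $K^3/N\le N^{-3\eps}$ and $K/Y\le N^{-5/24}$, so this is $O(N^{1-\eps}/K)$. By \eqref{expand} we obtain $|\rho_N(x)|\lesssim N^{-\eps}/L$.
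\end{proof}

\section{The Maximal Inequality}

For $M\in\D$ and a Borel set $B\subset\R$ define
\[
\Sigma_M\coloneqq\bigcup_{x_0\le n\le4M}(a(n)-3,\,a(n)+3),\qquad\cost_M(B)\coloneqq|B+\Sigma_M|.
\]
The set function $\cost_M$ is monotone, subadditive and translation invariant. It bounds the measure of the set reached from $B$ by all the kernels $\sigma_N$ with $N\le M$. The first lemma shows that the sets in Proposition~\ref{corr} have small cost at scales below $N$.

\begin{lemma}\label{costlemma}
Let $M,N\in\D$ with $M\le N$. For every interval $I$ and every $R\in\mathcal R_N$,
\[
\cost_M(I)\lesssim|I|+\frac MN\,L,\qquad\cost_M(B_{N,R})\lesssim w_R\sqrt{MN}.
\]
\end{lemma}

\begin{proof}
The set $\Sigma_M$ lies in an interval of length $O(Ma'(M))$, and $a'(M)\le K$. This gives the first bound.

Every point of $B_{N,R}+\Sigma_M$ has the form $a(n)+jK+O(w_R)$, with $x_0\le n\le4M$ and $|j|\le R$. By \eqref{kappa}, the points with $n\le x_0+2R$ fill a set of measure
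\[
\lesssim(R+1)^2w_R\lesssim N^{1/4}w_R.
\]
Suppose that $n>x_0+2R$, and put $n'=n+j$. Then $x_0\le n'\le6M$, and every $t$ between $n$ and $n'$ satisfies $n'/3\le t\le6N$. The last condition in \eqref{reg} gives
\[
|a'(t)-K|=\Big|\int_t^N\Delta(s)\frac{ds}s\Big|\lesssim\Delta\,(N/t)^{1/2}\qquad(x_0\le t\le6N).
\]
Hence our point lies within $O(w_R(N/n')^{1/2})$ of $a(n')$. Summing these lengths over $n'\le6M$ proves the second bound.
\end{proof}

\begin{proposition}\label{maximal}
Let $\omega(t)\coloneqq1+\max\{\log\ell_N:N\in\D,\ N\le t^2\}$, with $\max\emptyset=0$. There is a constant $C_1=C_1(\eps)$ such that for every bounded, compactly supported Borel function $F\ge0$ on $\R$,
\[
\Big|\Big\{\sup_{N\in\D}\sigma_N*F>C_1\Big\}\Big|\lesssim\int F(y)\,\omega(F(y))\,dy.
\]
\end{proposition}

\begin{proof}
By monotone convergence we may restrict to scales $N\le N_1$, for some $N_1\in\D$. All scales below lie in this finite range.

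\medskip\noindent\textbf{Selection.}
We go through the scales $M$ in decreasing order, starting with all of $\R$. At scale $M$, as long as what remains contains a Borel set $B$ with $\int_BF>\cost_M(B)$, we remove one such set. A nonempty set has cost at least $6$, so this stops after finitely many steps.

Let $U_M$ be the union of the sets removed at scale $M$, and let $V_M$ be what remains afterwards. The sets $U_M$ are disjoint, and $\cost_M(U_M)\le\int_{U_M}F$. Therefore
\begin{equation}\label{Omega}
\Omega\coloneqq\bigcup_M(U_M+\Sigma_M)\qquad\text{satisfies}\qquad|\Omega|\le\|F\|_1.
\end{equation}
Let $\tau(y)$ be the least $M$ with $y\in V_M$, and put $\tau(y)=\infty$ if there is none. Then $\{\tau\le M\}=V_M$. The stopping rule, applied to $B\cap V_M$, gives
\begin{equation}\label{frostman}
\int_BF\,\one_{\tau\le M}\le\cost_M(B)\qquad\text{for every Borel set }B.
\end{equation}
At scale $N$ we split
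\[
F=F\one_{\tau>N}+p_N+g_N,\qquad p_N\coloneqq F\,\one_{N\ell_N^{-4}<\tau\le N}\,\one_{F>N^{1/2}}.
\]

\medskip\noindent\textbf{The first two pieces.}
We have $\{\tau>N\}=\bigcup_{M\ge N}U_M$, and $\sigma_N$ vanishes outside $\Sigma_M$ for $M\ge N$. So $\sigma_N*(F\one_{\tau>N})$ vanishes outside $\Omega$.

If $p_N(y)\ne0$, then $N<F(y)^2$ and $\tau(y)\le N<\tau(y)\ell_N^4$. For a given $y$ this happens for $O(\omega(F(y)))$ values of $N$. Hence
\begin{equation}\label{mid}
\sum_N\|\sigma_N*p_N\|_1\lesssim\int F\,\omega(F).
\end{equation}

\medskip\noindent\textbf{The third piece.}
Note that $0\le g_N\le F\one_{\tau\le N}$. By \eqref{basic}, \eqref{frostman} and Lemma~\ref{costlemma},
\begin{equation}\label{smoothpart}
\|\beta_N*g_N\|_\infty\lesssim1.
\end{equation}
We estimate
\[
\|\nu_N*g_N\|_2^2=\iint\rho_N(y-z)g_N(y)g_N(z)\,dy\,dz
\]
by Proposition~\ref{corr}. All three kernels there are even. At the price of a factor $2$, we may thus restrict each resulting integral to $\tau(z)\le\tau(y)$.

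For the two nonsingular kernels, apply \eqref{frostman} with $M=\tau(y)$, together with Lemma~\ref{costlemma}. This bounds the integral in $z$ by a constant times
\[
\frac1L\Big(LN^{-1/3}+\frac{\tau(y)}NL\Big)+\frac{N^{-\eps}}L\cdot L\lesssim N^{-\eps}+\frac{\tau(y)}N.
\]
For the kernel $\kappa_N$, put $g'=F\one_{F\le N^{1/2}}$ and $g''=F\one_{\tau\le N\ell_N^{-4}}$. Since $g_N\le g'+g''$ and $g_N\le F$,
\[
g_N(y)g_N(z)\le g'(y)F(z)+F(y)g'(z)+g''(y)g''(z).
\]
By \eqref{kappa}, the first two terms contribute at most $2N^{1/2}\|\kappa_N\|_1\|F\|_1\lesssim N^{-3/8}\|F\|_1$. In the third term we again restrict to $\tau(z)\le\tau(y)$. By \eqref{frostman} and Lemma~\ref{costlemma}, the integral in $z$ is at most
\[
\frac1N\sum_{R\in\mathcal R_N}\frac{\cost_{\tau(y)}(B_{N,R})}{w_R}\lesssim\ell_N\Big(\frac{\tau(y)}N\Big)^{1/2}\le\Big(\frac{\tau(y)}N\Big)^{1/4}.
\]
The last step uses $\tau(y)\le N\ell_N^{-4}$, which holds when $g''(y)\neq0$. Altogether,
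\begin{equation}\label{ltwo}
\sum_N\|\nu_N*g_N\|_2^2\lesssim\int F(y)\sum_N\Big(N^{-\eps}+\Big(\frac{\tau(y)}N\Big)^{1/4}\one_{\tau(y)\le N}\Big)\,dy\lesssim\|F\|_1.
\end{equation}

Outside $\Omega$, the bound \eqref{smoothpart} gives
\[
\sup_N\sigma_N*F\le\sum_N\sigma_N*p_N+O(1)+\Big(\sum_N|\nu_N*g_N|^2\Big)^{1/2}.
\]
The proposition follows from \eqref{Omega}, \eqref{mid}, \eqref{ltwo} and Chebyshev's inequality.
\end{proof}

\section{Perron Trees in the Integers}

Both lower bounds come from the next proposition. It uses only the behaviour of $a$ on one interval, and $\Delta$ is now a free parameter.

\begin{proposition}\label{perron}
There are absolute constants $H_0,\gamma>0$ with the following property. Let $H\ge H_0$ and $N$ be integers, let $\Delta>0$, and let $a\colon[1,\infty)\to\R$ be $C^2$ on $[N/2,HN]$. Assume that
\begin{equation}\label{perronhyp}
\tfrac12\Delta\le ta''(t)\le2\Delta\ \text{ on }[N/2,HN],\qquad a'(N)\ge8^H(1+\Delta),\qquad N\ge8^H(1+1/\Delta).
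\end{equation}
Then there is a nonempty finite set $E\subset\Z$ such that
\[
S\coloneqq\Big\{x\in\Z:\max_{n\le HN}\frac1n\sum_{m=1}^n\one_E(x-\lfloor a(m)\rfloor)\ge\frac\gamma N\Big\}\qquad\text{satisfies}\qquad\#S\ge\gamma N\log H\cdot\#E.
\]
\end{proposition}

\begin{proof}
We repeatedly use that
\begin{equation}\label{slopes}
\tfrac12\Delta\log(t/s)\le a'(t)-a'(s)\le2\Delta\log(t/s)\qquad(N/2\le s\le t\le HN).
\end{equation}
Let $D=\lceil1/\Delta\rceil$ and $W=D\Delta$. Then $1\le W\le1+\Delta$ and $N\ge8^HD$. For $d\in\{0,1\}^H$ put
\[
j_d\coloneqq D\sum_{k=1}^Hd_k2^k,\qquad y_d\coloneqq D\sum_{k=1}^Hd_k2^ka'(kN),
\]
and let
\[
E\coloneqq\Z\cap\bigcup_d[y_d-3W,\,y_d+3W].
\]
Then $1\le\#E\le7\cdot2^HW$. For $N\le n\le HN$ and $s\in\R$ define
\[
\pi_n(d)\coloneqq y_d-j_da'(n)=D\sum_{k=1}^Hd_k2^k\big(a'(kN)-a'(n)\big),\qquad u_n(s)\coloneqq\#\{d:|s-\pi_n(d)|\le W\}.
\]
Thus $u_n$ is the multiplicity function of a projection of the planar set $\{(j_d,y_d)\}$, and $\|u_n\|_1=2^{H+1}W$.

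\medskip\noindent\textbf{From projections to averages.}
Let $n\in[N,HN]$ be an integer, let $x=a(n)+s$, and suppose that $|s-\pi_n(d)|\le W$. We have $j_d\le2^{H+1}D\le N/2$, and
\[
x-a(n-j_d)-y_d=\big(s-\pi_n(d)\big)+\big(a(n)-a(n-j_d)-j_da'(n)\big).
\]
By Taylor's formula the last bracket has size at most $8\cdot4^HDW/N\le W$. Taking integer parts causes an error smaller than $1\le W$. Thus $\lfloor x\rfloor-\lfloor a(n-j_d)\rfloor\in E$. The integers $j_d$ are distinct, so
\[
\frac1n\sum_{m=1}^n\one_E\big(\lfloor x\rfloor-\lfloor a(m)\rfloor\big)\ge\frac{u_n(s)}n.
\]
By \eqref{slopes}, $u_n$ is supported where
\[
|s|\le W(1+2^{H+2}\log H)<\tfrac12a'(N).
\]
Since $a(n+1)-a(n)\ge a'(N)$, the functions $u_n(\cdot-a(n))$ have disjoint supports. We conclude that
\begin{equation}\label{Slower}
\#S\ge\sum_{N\le n\le HN}\big|\{s:u_n(s)\ge\gamma n/N\}\big|.
\end{equation}

Fix a power of two $R$ with $R_0\le R\le H/4$, where $R_0$ is a large absolute constant. Let $I_R=\Z\cap[RN,2RN)$. We estimate the part of \eqref{Slower} with $n\in I_R$.

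\medskip\noindent\textbf{The supports are small.}
Let $n\in I_R$ and $m=\lfloor n/N\rfloor$. By \eqref{slopes}, the digits $d_1,\dots,d_m$ change $\pi_n(d)$ by at most
\[
2W\sum_{k=1}^m2^k\log\frac{m+1}k\lesssim\frac{2^mW}m.
\]
The other digits can be chosen in $2^{H-m}$ ways. Hence each $u_n$ has support of measure $O(2^HW/R)$, and
\begin{equation}\label{support}
\sum_{n\in I_R}|\{u_n\ne0\}|\le C_2\,2^HWN
\end{equation}
for an absolute constant $C_2$.

\medskip\noindent\textbf{The multiplicities are not too large.}
We have
\[
\sum_{n\in I_R}\|u_n\|_2^2\le2W\sum_{d,d'}\#\{n\in I_R:|\pi_n(d)-\pi_n(d')|\le2W\}.
\]
The diagonal $d=d'$ contributes $2^{H+1}WRN$. For $d\ne d'$ let $k$ be the largest index with $d_k\ne d_k'$.

Suppose first that $k>4R$. Fix $n\in I_R$ and put $t_l=a'(lN)-a'(n)$. By \eqref{slopes},
\[
0\le t_l\le t_{k-1}\ \ (2R\le l<k),\qquad|t_l|\le2\Delta\log(2R)\ \ (l<2R),\qquad t_k-t_{k-1}\ge\frac\Delta{2k}.
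\]
It follows that
\[
|\pi_n(d)-\pi_n(d')|\ge D\Big(2^kt_k-\sum_{l<k}2^l|t_l|\Big)\ge W\Big(\frac{2^k}{2k}-2^{2R+1}\log(2R)\Big)>2W.
\]
So these pairs do not contribute.

Suppose next that $k\le4R$. Then $j_d-j_{d'}=Dq$ for an integer $q$ with $0<|q|<2^{4R+1}\le N$. The pair $(d,q)$ determines $d'$. On $[RN,2RN]$ the function $t\mapsto\pi_t(d)-\pi_t(d')$ is monotone, with derivative of size at least $|q|W/(4RN)$. It therefore lies in $[-2W,2W]$ for $O(RN/|q|)$ integers $t$. Summing over $d$ and $q$, we get
\begin{equation}\label{second}
\sum_{n\in I_R}\|u_n\|_2^2\lesssim2^HWR^2N.
\end{equation}

\medskip\noindent\textbf{Conclusion.}
The total mass $\sum_{n\in I_R}\|u_n\|_1$ equals $2^{H+1}WRN$. By \eqref{support}, the pairs $(n,s)$ with $u_n(s)<R/C_2$ carry at most half of it. The Cauchy--Schwarz inequality and \eqref{second} give
\[
\sum_{n\in I_R}|\{u_n\ge R/C_2\}|\gtrsim\frac{(2^HWRN)^2}{2^HWR^2N}=2^HWN\gtrsim N\cdot\#E.
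\]
If $\gamma\le1/(2C_2)$, then $R/C_2\ge\gamma n/N$ on $I_R$. There are $\gtrsim\log H$ admissible values of $R$. The proposition now follows from \eqref{Slower}, once $\gamma$ is small enough.
\end{proof}

\section{Concluding the Proofs of Theorems~\ref{thmA} and~\ref{thmB}}

We first return to the integers. Let $a$ be $(\eps,x_0)$-regular and $N_0=\min\D$. Let $\M^0$ be defined like $\M_a$, with the supremum restricted to $N\le N_0$. Given a finitely supported $f\ge0$ on $\Z$, put $F(y)=f(\lfloor y\rfloor)$. Since $\psi=1$ on $[-2,2]$,
\[
\frac1N\sum_{N\le n\le2N}f\big(\lfloor x\rfloor-\lfloor a(n)\rfloor\big)\le\sigma_N*F(x)\qquad(x\in\R,\ N\in\D).
\]
Splitting an average into dyadic blocks gives
\[
\M_af(\lfloor x\rfloor)\le\M^0f(\lfloor x\rfloor)+2\sup_{N\in\D}\sigma_N*F(x).
\]
Proposition~\ref{maximal} therefore yields
\begin{equation}\label{discrete}
\#\{\M_af>2C_1+1\}\lesssim_\eps\#\{\M^0f>1\}+\sum_{x\in\Z}f(x)\,\omega(f(x)).
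\end{equation}
By monotone convergence this holds for all $f\ge0$.

\begin{proof}[Proof of Theorem~\ref{thmA}(i)]
By Lemma~\ref{hardy} and \eqref{kappa}, the function $a$ is regular, $t\,\omega(t)\lesssim_a\Phi_a(t)$, and $\Phi_a(Ct)\lesssim_{a,C}\Phi_a(t)$ for each $C\geq1$. The operator $\M^0$ is bounded on $\ell^1$, and $t\le\Phi_a(t)$. So \eqref{discrete}, applied to a multiple of $|f|$, gives \eqref{orlicz}. By Calder\'on's transference argument \cite{Ca}, on every system
\begin{equation}\label{ergmax}
\mu\Big\{\sup_NA_N|f|>\lambda\Big\}\lesssim_a\int\Phi_a(|f|/\lambda)\,d\mu.
\end{equation}

We use the following result of \cite{BKQW}. Let $a$ be a Hardy field function of polynomial growth. Suppose there is $\delta>0$ such that, for every real polynomial $p$, $|a(x)-p(x)|\ge x^\delta$ for large $x$. Then $A_Nf$ converges almost everywhere for every $f\in L^2(\mu)$. Admissible functions satisfy the hypothesis with $\delta=1$.

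Now let $\int\Phi_a(|f|)\,d\mu<\infty$. The averages of $f\one_{|f|\le k}$ converge almost everywhere. For each $\lambda>0$, dominated convergence gives $\int\Phi_a(|f|\one_{|f|>k}/\lambda)\,d\mu\to0$ as $k\to\infty$. By \eqref{ergmax}, $A_Nf$ converges almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}(ii)]
For a large integer $N$ put $H=\lfloor\log_8\Lambda(N)\rfloor$ and $\Delta=\Delta(N)$. By \eqref{slow} and \eqref{cone},
\[
\Big|\log\frac{\Delta(t)}{\Delta(N)}\Big|\lesssim_a\frac{\log(2H)}{\Lambda(N)}=o(1)\qquad(N/2\le t\le HN).
\]
Also $a'(N)=\Lambda(N)(1+\Delta)\ge8^H(1+\Delta)$, and $8^H(1+1/\Delta)\lesssim_a\log^3N$. So \eqref{perronhyp} holds for all large $N$. Let $E$ and $S$ be the finite sets given by Proposition~\ref{perron}.

We transplant these sets to the system. Fix $i\in\N$, and take $N$ so large that $\#S\ge i$. Rokhlin's lemma provides, for any large $P$, disjoint sets $B,TB,\dots,T^{P-1}B$ whose union has measure at least $1-e^{-i}$. Choose a random set $Z\subset\Z$ by including each integer independently with probability $i/\#S$. A given integer lies outside $Z-S$ with probability at most $e^{-i}$. It lies in $Z-E$ with probability at most $i\,\#E/\#S$. By Markov's inequality we may fix $Z$ such that
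\[
\#\{0\le k<P:k\notin Z-S\}\le3e^{-i}P,\qquad\#\{0\le k<P:k\in Z-E\}\le\frac{3iP}{\gamma N\log H}.
\]
Let $E'$ be the union of the levels $T^kB$ with $0\le k<P$ and $k\in Z-E$.

If $k=z-x$ with $z\in Z$ and $x\in S$, then $x-\lfloor a(m)\rfloor\in E$ implies $k+\lfloor a(m)\rfloor\in Z-E$. Hence $\sup_nA_n\one_{E'}\ge\gamma/N$ on every level $T^kB$ with $k\in Z-S$, except for a number of levels at the two ends that does not depend on $P$. For large $P$ we obtain
\begin{equation}\label{tower}
\mu(E')\lesssim\frac i{N\log\log\Lambda(N)},\qquad\mu\Big\{\sup_nA_n\one_{E'}<\frac\gamma N\Big\}\le5e^{-i}.
\end{equation}

For each $i$ choose a large $t_i$, apply this with $N=\lfloor t_i/i\rfloor$, and put $f_i=t_i\one_{E'}$. We may assume $t_i\le N^2$, so that $\Lambda(t_i)\le4\Lambda(N)$. Then \eqref{tower} gives
\[
\int\big(f_i+\Phi(f_i)\big)\,d\mu\lesssim i^2\,\frac{t_i+\Phi(t_i)}{\Phi_a(t_i)}.
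\]
Since $\Lambda\to\infty$ and $\liminf\Phi/\Phi_a=0$, we can choose $t_i$ so that this integral is at most $2^{-i}$.

Let $f=\sup_if_i$. By the Borel--Cantelli lemma, almost everywhere only finitely many $f_i$ are nonzero. Therefore $\int(f+\Phi(f))\,d\mu\le1$. By \eqref{tower}, $\sup_nA_nf\ge\gamma i$ outside a set of measure $5e^{-i}$, for every $i$. So $\sup_nA_nf=\infty$ almost everywhere. Each $A_nf$ is finite almost everywhere, and hence $\limsup_nA_nf=\infty$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
For $a(x)=x^c$ we have $\theta=t\Delta'/\Delta=c-1$ and $\Lambda\le1/(c-1)$. Thus $\Phi_a(t)\simeq_ct$, and the first assertion follows from Theorem~\ref{thmA}(i).

Let $1<c\le c_0$ and $\eps=\min\{1/30,(4/3-c_0)/2\}$. Choose $x_\eps$ such that $t^\eps\ge2$ and $t^{1/8}\ge\log_2t$ for $t\ge x_\eps$. Then $x^c$ is $(\eps,x_0)$-regular with
\[
x_0=\max\{x_\eps,\,2^{1/(c-1)}\}.
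\]
Since $N_0\le8x_0$, we have $N_0^{c-1}\lesssim_\eps1$. The integers $\lfloor n^c\rfloor$, $n\le N$, are distinct and lie in $[1,N^c]$. So $\M^0f$ is at most $O_\eps(1)$ times the Hardy--Littlewood maximal function of $f$. By \eqref{kappa}, $\omega\lesssim_\eps\log\log(20+1/(c-1))$. The upper bound now follows from \eqref{discrete} and homogeneity.

The norm is always at least $1$, so for the lower bound we may assume that $c-1$ is small. Put
\[
H=\Big\lfloor\log_8\frac1{2(c-1)}\Big\rfloor.
\]
Choose $N\ge2\cdot8^H$ so large that $\Delta\coloneqq c(c-1)N^{c-1}\ge1$. Then $a'(N)=\Delta/(c-1)\ge8^H(1+\Delta)$. Also $ta''(t)/\Delta=(t/N)^{c-1}\in[1/2,2]$ on $[N/2,HN]$. Proposition~\ref{perron} applies and gives
\[
\|\M_c\|_{\ell^1\to\ell^{1,\infty}}\ge\frac\gamma N\cdot\frac{\#S}{\#E}\ge\gamma^2\log H\gtrsim\log\log\frac1{c-1}.\qedhere
\]
\end{proof}

\end{document}
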